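\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BA}{\mathbb A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CW}{\mathcal W}
\newcommand{\cC}{\mathtt C}
\newcommand{\gcrys}{\fg\text{-}\mathtt{Crys}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{{\underline\lambda}}
\newcommand{\uz}{{\underline z}}
\newcommand{\uw}{{\underline w}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
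\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Kac--Moody crystals and monodromy of Bethe vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fg$ be a symmetrizable Kac--Moody algebra. We construct commutative algebras, depending on $n$ points of the line, which act on the multiplicity spaces of a tensor product of $n$ integrable highest weight modules. For real points they have simple spectrum. Their eigenlines diagonalize the Gaudin Hamiltonians and extend to a covering of the real Deligne--Mumford space.

We prove that the coboundary category defined by these coverings is the category of $\fg$-crystals with the Kamnitzer--Tingley commutor. Thus Etingof's conjecture on the monodromy of Bethe vectors, proved for semisimple $\fg$ by Halacheva, Kamnitzer, Rybnikov and Weekes, holds for every symmetrizable Kac--Moody algebra.

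The proof rests on two results of independent interest. The closure of the graph of the differential of the master function is smooth, and the monoidal category of crystals has only one coboundary structure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Crystals and the cactus group}
Let $\fg$ be a symmetrizable Kac--Moody algebra. A dominant integral weight $\la\in\Lambda_+$ determines an irreducible module $V(\la)$ and a crystal $B(\la)$. Disjoint unions of the $B(\la)$, with strict morphisms, form a monoidal category $\gcrys$. Kamnitzer and Tingley \cite{KT} defined a commutor on it by the rule $b_\la\otimes b\mapsto b_\mu\otimes b^*$ on highest weight elements, where $*$ is Kashiwara's involution. In finite type this is the commutor of Henriques and Kamnitzer \cite{HK}. Savage \cite{Sa} showed that it makes $\gcrys$ a coboundary category for every symmetrizable $\fg$. So the cactus group $C_n$ acts on the union of the sets
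$$B(\ul)^\mu=\Hom(B(\mu),B(\la_1)\otimes\dots\otimes B(\la_n)).$$

The group $C_n$ is also the $S_n$-equivariant fundamental group of the real locus of $\CM_{n+1}=\overline M_{0,n+1}$. When $\fg$ is semisimple, the eigenlines of the Gaudin algebras in
$$V(\ul)^\mu=\Hom_\fg(V(\mu),V(\ul)),\qquad V(\ul)=V(\la_1)\otimes\dots\otimes V(\la_n),$$
form a covering of $\CM_{n+1}(\R)$. Etingof conjectured that its monodromy is the action on crystals. This was proved for $\mathfrak{sl}_2$ by Rybnikov \cite{R1}, in type A by White \cite{W}, and for all semisimple $\fg$ by Halacheva, Kamnitzer, Rybnikov and Weekes \cite{HKRW}, whose main theorem recovers the coboundary category $\gcrys$ from the coverings. Kamnitzer and Rybnikov \cite{KR} later recovered its forgetful functor to sets as well, again for semisimple $\fg$.

\begin{quest}
Do such coverings exist for an arbitrary symmetrizable $\fg$, and do they recover $\gcrys$?
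\end{quest}

We show that the answer is yes. The proof in \cite{HKRW} uses the Feigin--Frenkel centre to define the algebras, a reduction to finite type of rank two to recognize the crystals, and the longest element of the Weyl group to identify the commutor. All three have to be replaced.

\subsection{Bethe algebras and their spectra}\label{ss:introBethe}
Fix distinct points $\uz=(z_1,\dots,z_n)$ of $\C$ and $\beta=\sum m_i\al_i$ with $m_i\in\Z_{\ge0}$. Let $V(\ul)[\beta]$ be the weight space of weight $\sum\la_k-\beta$; we call $\beta$ its \emph{depth}. Take variables $t_a$ indexed by a set $A$ of size $m=\sum m_i$, of which $m_i$ have colour $i(a)=i$. Put $\al_a=\al_{i(a)}$ and $\al_T=\sum_{a\in T}\al_a$ for $T\subset A$.

The quotient $\BA^\beta$ of $\C^A$ by $S_\beta=\prod S_{m_i}$ is the space of coloured divisors $y=\sum\al_a\cdot t_a$, or equivalently of tuples of monic polynomials $y_i(x)=\prod_{i(a)=i}(x-t_a)$. A divisor is \emph{simple} if the $t_a$ differ from each other and from the $z_k$. The master function is
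$$\Phi=\sum_{a<b}(\al_a,\al_b)\log(t_a-t_b)-\sum_{a,k}(\al_a,\la_k)\log(t_a-z_k).$$
For $\chi\in\fh^*$, a \emph{solution} is a simple divisor satisfying the Bethe equations
\begin{equation}\label{eq:BAE}
\partial_a\Phi=(\chi,\al_a),\qquad a\in A.
\end{equation}
It is \emph{nondegenerate} if the Hessian of $\Phi$ is nonzero there.

There can be too few solutions even for $\mathfrak{sl}_3$ \cite{MV2}, so we enlarge the set. Let $\CL\subset T^*\BA^\beta$ be the closure of the graph of $d\Phi$ over the simple divisors. The \emph{Bethe scheme} $\Sigma_\chi(\uz)\subset\BA^\beta$ is the scheme-theoretic intersection of $\CL$ with the graph of $\sum(\chi,\al_a)\,dt_a$. Call $\chi$ \emph{nonresonant} if $(\chi,\al_T)\neq0$ for all nonempty $T\subset A$.

\begin{thm}\label{th:Bethe}
Let $z_1,\dots,z_n$ be distinct complex numbers.
\begin{enumerate}
\item For nonresonant $\chi$, the algebra $\CO(\BA^\beta)$ acts on $V(\ul)[\beta]$, making it a free module of rank one over $\CO(\Sigma_\chi(\uz))$.
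\item If $\mu=\sum\la_k-\beta$ is dominant, then $\CO(\BA^\beta)$ acts on $V(\ul)^\mu$, making it a free module of rank one over $\CO(\Sigma_0(\uz))$.
\item If $\uz$ and $\chi$ are real, then both schemes are reduced and consist of real points. In particular, both actions have simple spectrum.
\end{enumerate}
\end{thm}

We call the images of these actions the inhomogeneous and homogeneous \emph{Bethe algebras}, and denote them by $\CA_\chi(\uz)$ and $\CA(\uz)$. For real $\uz$, the eigenlines of $\CA(\uz)$ are eigenlines of the quadratic Gaudin Hamiltonians. For semisimple $\fg$ they are exactly the lines studied in \cite{HKRW} (Proposition \ref{pr:compare}).

\subsection{The monodromy of eigenlines}
Fix a real $\chi$ with $(\chi,\al_i)>0$ for all $i$, and let $\CE_\chi(\la)$ be the set of eigenlines of the one-point algebra $\CA_\chi(0)$ in the weight spaces of $V(\la)$. We use the notion of a coloured operadic covering and the coboundary category attached to it in \cite[\S4]{HKRW}, except that objects may be infinite graded sets. The construction is recalled in Section \ref{ss:cover}. The following is the main result.

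\begin{thm}\label{th:main}
Let $\fg$ be any symmetrizable Kac--Moody algebra.
\begin{enumerate}
\item The eigenlines of $\CA(\uz)$ in $V(\ul)^\mu$ extend to coverings $\CE(\ul)^\mu\to\CM_{n+1}(\R)$, which form a $\Lambda_+$-coloured operadic covering $\CE$.
\item The coboundary category $\cC(\CE)$ is equivalent to $\gcrys$, with the simple object labelled by $\la$ going to $B(\la)$.
\item The sets $\CE_\chi(\la)$ define a monoidal functor from $\cC(\CE)$ to sets. The equivalence identifies it with the forgetful functor.
\end{enumerate}
\end{thm}

\begin{cor}
There are bijections between the fibres of $\CE(\ul)^\mu$ over a base point and the sets $B(\ul)^\mu$ which carry the monodromy action of $C_n$ to its action by crystal commutors.
\end{cor}

\subsection{Outline of the proof}
In Section \ref{se:operators} we give each variable $t_a$ its own generator $f_a$ in a free algebra, and find an operator $L_a$ whose eigenvalue on a Bethe vector is $t_a$. Symmetric polynomials in the $L_a$ descend to $V(\ul)$. In Section \ref{se:scheme} we prove that $\CL$ is smooth, by showing that its Zariski tangent spaces are isotropic. This yields Theorem \ref{th:Bethe} in Section \ref{se:cyclic}. Section \ref{se:cover} computes the limits of eigenlines as points collide or move apart.

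The crystal structure on $\CE_\chi(\la)$ is then read off from tensor products (Section \ref{se:equiv}), and it is identified with $B(\la)$ by a recognition theorem (Section \ref{se:crystals}). The commutor does not need to be computed, because of the following result.

\begin{thm}\label{th:unique}
The Kamnitzer--Tingley commutor is the only coboundary structure on the monoidal category $\gcrys$.
\end{thm}

\subsection{Related work}
For semisimple $\fg$, cyclicity and simple spectrum for Gaudin algebras are due to Mukhin, Tarasov and Varchenko \cite{MTV} in type A, and to Feigin, Frenkel and Rybnikov \cite{FFRy,R2} in general. Higher Gaudin Hamiltonians for affine $\fg$ are the subject of conjectures in \cite{FF,LVY}. We do not compare our operators with those, nor do we study monodromy in $\chi$. Kirillov--Reshetikhin crystals of type A, which are affine crystals of a different kind, were obtained from Yangians in \cite{KMR}.

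Several ingredients are borrowed. The weight function and its relation to the Shapovalov form come from Schechtman and Varchenko \cite{SV}, and the norm formula from Varchenko \cite{V}. The operators $L_a$ are the dynamical Hamiltonians of Felder, Markov, Tarasov and Varchenko \cite{FMTV} for a weight in which no colour is repeated. The reproduction procedure is due to Mukhin and Varchenko \cite{MV1}, as is the idea of combining it with the Casimir eigenvalue \cite{MV3}. From \cite{HKRW} we take the categorical framework, the use of inhomogeneous models to build a monoidal functor, and the eigenvalue ordering argument for $\mathfrak{sl}_2$. Our recognition theorem is a version of Joseph's theorem on closed families \cite[\S6.4]{J} which does not assume connectedness.

\subsection{Notation}
Fix an invariant form with $(\al_i,\al_i)>0$, and a lattice of real integral weights containing the simple roots $\al_i$ and fundamental weights $\omega_i$, $i\in I$. Its dominant elements form $\Lambda_+$. We scale the generators so that $(e_i,f_i)=1$. Put $\rho=\sum\omega_i$ and $c(\nu)=(\nu,\nu+2\rho)$. Then
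\begin{equation}\label{eq:c}
c(\nu)-c(\nu-\al_T)=2(\nu,\al_T)-2\sum_{a<b\in T}(\al_a,\al_b)=\bigl(\al_T,\ \nu+(\nu-\al_T)+2\rho\bigr).
\end{equation}
In particular, this is positive if $T\ne\emptyset$ and both $\nu$ and $\nu-\al_T$ are dominant.

We write $M(\nu)$ for a Verma module, $S$ for the Shapovalov form and its tensor products, and $K_\al=\sum_j f_\al^je_\al^j$ for dual bases of $\fg_{\mp\al}$. We use the following facts from \cite[Chapters 2, 5, 10, 11]{Kac}.
\begin{itemize}
\item The operator $K=\sum_{\al>0}K_\al$ acts by $\frac12(c(\nu)-c(\mu))$ on the $\mu$ weight space of a module of highest weight $\nu$.
\item The module $V(\ul)$ is completely reducible, and $S$ is positive definite on its real form.
\item If $\mu\neq\la$ is a weight of $V(\la)$, then $c(\mu)<c(\la)$.
\item A root of positive norm is real. It has multiplicity one, and the only other root proportional to it is its negative.
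\end{itemize}
We identify $V(\ul)^\mu$ with the space of singular vectors of weight $\mu$.

\section{Inhomogeneous Bethe algebras}\label{se:operators}

\subsection{The weight function}
At first we allow the numbers $(\al_i,\al_j)=(\al_j,\al_i)$, $(\al_i,\la_k)$, $(\al_i,\chi)$ and $z_k$ to be arbitrary, with $\chi$ nonresonant. We call them the \emph{data}.

Let $\widetilde\CF$ have as a basis the $n$-tuples of words in letters $f_a$, $a\in A$, in which each letter occurs exactly once in total. Replacing $f_a$ by $f_{i(a)}$ identifies the coinvariants $\CF=\widetilde\CF_{S_\beta}$ with the depth $\beta$ part of a tensor product of Verma modules without Serre relations. So $\CF$ carries a form $S$. For $T\subset A$ put
$$b(t_T;z)=\sum\frac{f_{a_1}\cdots f_{a_p}}{(t_{a_1}-t_{a_2})\cdots(t_{a_{p-1}}-t_{a_p})(t_{a_p}-z)},\qquad
\tilde u(t)=\sum_{A=A_1\sqcup\dots\sqcup A_n}\ \bigotimes_k b(t_{A_k};z_k),$$
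where the first sum is over the orderings of $T$. Let $u(t)$ be the image of $\tilde u(t)$ in $\CF$, or in a quotient of $\CF$. Its value at a solution is a \emph{Bethe vector}.

We recall some properties from \cite{SV}. The coordinates of $\tilde u$ will be called \emph{chain functions}. For distinct $z_k$ they are linearly independent, as iterated residues show. Given a forest on the vertices $t_a,z_k$ with exactly one $z_k$ in each component, the product of the inverse differences along its edges is, up to sign, the sum of the chain functions of its linear extensions.

In particular, the coproduct of $b(t_T;z)$ is $\sum_{T=T'\sqcup T''}b(t_{T'};z)\otimes b(t_{T''};z)$. Hence, for $T\neq\emptyset$, the element $\ell_T=-\lim_{z\to\infty}z\,b(t_T;z)$ is a Lie polynomial in the $f_a$. It acts on tensor products by the Leibniz rule.

Write $\Phi=\sum_la_l\log l(t)$, where the $l$ are affine functions. Then
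\begin{align}
e_i\,u(t)&=-\sum_{i(a)=i}\partial_a\Phi\cdot u(t_{A\setminus a}),\label{eq:eu}\\
S(u(t),u(t'))&=\sum_{\pi\in S_\beta}\det N(t,\pi t'),\qquad N(t,t')=-\sum_l\frac{a_l\,dl\otimes dl}{l(t)\,l(t')}.\label{eq:SV}
\end{align}
The second formula is the identification in \cite[\S6]{SV} of $S$ with the contravariant form of the arrangement, rewritten by the Cauchy--Binet formula; compare \cite[\S4.1]{V}. The matrix $N(t,t')$ sends $t-t'$ to $d\Phi(t)-d\Phi(t')$, which vanishes if both points satisfy \eqref{eq:BAE}. This gives the theorem of \cite{V} for any $\chi$.

\begin{lem}\label{le:norm}
Bethe vectors of distinct solutions in $\BA^\beta$ are orthogonal. At a solution, $S(u(t),u(t))$ is the Hessian of $\Phi$.
\end{lem}

\subsection{The operators}
Put $\partial_T=\sum_{a\in T}\partial_a$. Let $Z_a$ multiply a basis vector of $\widetilde\CF$ by $z_k$ if $f_a$ lies in its $k$th word.

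\begin{prop}\label{pr:L}
There are unique operators $L_a$ on $\widetilde\CF$ such that
\begin{equation}\label{eq:L}
L_a\tilde u(t)=Z_a\tilde u(t)+\sum_{T\ni a}\frac{\partial_T\Phi}{(\chi,\al_T)}\ \ell_T\,\tilde u(t_{A\setminus T}).
\end{equation}
The difference $L_a-Z_a$ is independent of $\uz$ and regular in the other data, so $L_a$ is defined for all $\uz\in\C^n$. Moreover:
\begin{enumerate}
\item $L_a\tilde u(t)=t_a\tilde u(t)$ at every solution.
\item For generic data, the vectors $\tilde u(t)$ at nondegenerate solutions form a basis.
\item The $L_a$ commute. The $S_\beta$-invariant polynomials in them act on $\CF$ by $S$-symmetric operators.
\end{enumerate}
\end{prop}

\begin{proof}
The coefficient of a basis vector in $\ell_T\tilde u(t_{A\setminus T})$ vanishes unless $T$ is an initial segment of one of its words. In that case it is the chain function with the edge leaving $T$ deleted. Each term of $\partial_T\Phi$ is an edge joining $T$ to a vertex outside $T$. So the coordinates of the sum in \eqref{eq:L} are combinations of chain functions, with coefficients independent of $t$ and $\uz$. This proves existence, uniqueness and the dependence on the data.

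Writing $t_a-z_k$ as a sum of differences along a chain gives
$$(t_a-Z_a)\,\tilde u(t)=\sum_{T\ni a}\ell_T\,\tilde u(t_{A\setminus T}),$$
and (1) follows.

Now take real data with $(\al_i,\al_j)>0$, $(\al_i,\la_k)<0$, $(\chi,\al_i)>0$ and distinct $z_k$. Consider a chamber of the real arrangement in which all $t_a>\min z_k$. There $\operatorname{Re}\Phi-\sum(\chi,\al_a)t_a$ has negative definite Hessian, and it tends to $-\infty$ at the walls and at infinity. So the chamber contains a nondegenerate solution. There are $n(n+1)\cdots(n+m-1)=\dim\widetilde\CF$ such chambers. The resulting vectors $\tilde u(t)$ are nonzero and have distinct joint eigenvalues, so they form a basis. These data are Zariski dense, which proves (2) and commutativity.

By uniqueness, $S_\beta$ permutes the $L_a$, so invariant polynomials act on $\CF$. They are symmetric by (2) and Lemma \ref{le:norm}.
\end{proof}

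Thus $\CO(\BA^\beta)$ acts on $\CF$ and preserves the radical of $S$. For Kac--Moody data it therefore acts on $V(\ul)[\beta]$. This defines $\CA_\chi(\uz)$. It is generated by the power sums $p_{i,r}=\sum_{i(a)=i}L_a^r$. Translating $\uz$ adds a constant to each $L_a$, and
\begin{equation}\label{eq:scale}
L_a(\eps\uz,\chi)=\eps L_a(\uz,\eps\chi).
\end{equation}

\subsection{First properties}
By the \emph{spectrum} of an $\CO(\BA^\beta)$-module we mean its support. The \emph{field} of a divisor is the $\fh^*$-valued function
$$\xi(x)=\chi+\sum_k\frac{\la_k}{x-z_k}-\sum_a\frac{\al_a}{x-t_a}.$$
Equation \eqref{eq:BAE} says that the constant term of $(\al_a,\xi)$ at $t_a$ vanishes. In the next two lemmas the $\al_i$ are the simple roots of $\fg$, but the weights $\la_k$ are arbitrary unless stated otherwise.

\begin{lem}\label{le:cluster}
Let the $z_k$ be distinct, and let $y$ lie in the spectrum of $\CF$. Let $\gamma$ be the coefficient of $y$ at a point $x_0$. Put $\la=\la_k$ if $x_0=z_k$, and $\la=0$ if $x_0$ is unmarked.
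\begin{enumerate}
\item We have $c(\la-\gamma)=c(\la)$.
\item If $x_0$ is unmarked, the constant term of $(\gamma,\xi)$ at $x_0$ vanishes.
\item If $y$ is a nondegenerate solution, its generalized eigenspace is a line.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{pr:L}(2), $y$ is a limit of solutions for generic data, and its multiplicity is the number of these solutions. This gives (3). Let $T$ index the variables tending to $x_0$. Multiply \eqref{eq:BAE} by $t_a-z_k$ (by $t_a-x_0$ if $x_0$ is unmarked), sum over $T$, and pass to the limit. By \eqref{eq:c} this gives (1). Summing without the factor gives (2).
\end{proof}

\begin{lem}\label{le:props}
\begin{enumerate}
\item Suppose $\la_n=0$, and let $\CF'\subset\CF$ consist of the vectors of positive depth in the last factor. Then $\CF'$ is a submodule killed by $\prod_a(L_a-z_n)$, and $\CF/\CF'$ is the module for the first $n-1$ points.
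\item Suppose the $\la_k$ lie in $\Lambda_+$ and $\uz=0$. Then the $p_{i,r}$ with $r>0$ kill the singular vectors of $V(\ul)$.
\item Let $\beta^{(k)}$ be the depth in the $k$th factor. On a tensor product of highest weight $\fg$-modules we have, for $h\in\fh^*$,
\begin{equation}\label{eq:dyn}
\sum_a(h,\al_a)L_a=\sum_kz_k\,(h,\beta^{(k)})-\sum_{\al>0}\frac{(h,\al)}{(\chi,\al)}K_\al .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) The transposes $L_a^*$ act on the span of the chain functions. Since $z_n$ does not occur in $\Phi$, they preserve the span $C$ of the chain functions not involving $z_n$, and they act there as for $n-1$ points. If a chain function $g$ contains the edge from $t_a$ to $z_n$, then $(L_a^*-z_n)g\in C$ by \eqref{eq:L}. Hence $\prod_a(L_a^*-z_n)$ has image in $C$. Now dualize.

(2) By \eqref{eq:L}, the image of $p_{i,r}$ lies in $\sum_jf_jV(\ul)$, which is orthogonal to the singular vectors. The claim follows because $p_{i,r}$ is symmetric.

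(3) This is essentially in \cite{FMTV}. In view of \eqref{eq:L}, it suffices to prove that
$$e\,u(t)=-\sum_{\al_T=\al}k_e(t_T)\,\partial_T\Phi\cdot u(t_{A\setminus T})\quad\text{for } e\in\fg_\al,\quad\text{with } k_e(t_T)=(e,\ell_T).$$
A formula of this shape, with $k_e$ independent of $\ul$ and $\uz$, follows from \eqref{eq:eu} by induction. Indeed, a direct computation of the commutator gives
$$k_{[e_i,e]}(t_T)=\sum_{a\in T,\ i(a)=i}k_e(t_{T\setminus a})\sum_{b\in T\setminus a}\frac{(\al_a,\al_b)}{t_a-t_b}.$$
To identify $k_e$, take $n=1$, $A=T$ and $z\to\infty$. The leading terms of the two sides are $-(e,\ell_T)(\al,\la)/z$ and $-k_e\,(\al,\la)/z$.
\end{proof}

\subsection{Points moving apart}
Partition $\{1,\dots,n\}$ into subsets $P$, called \emph{petals} as in the cactus flower spaces of \cite{KR}. Let $\zeta_P(\tau)$ be meromorphic at $\tau=0$, and suppose that all the differences $\zeta_P-\zeta_{P'}$ have poles there. Put $z_k=\zeta_P(\tau)+w_k$ for $k\in P$. Let $\uw$ and the other data vary in a connected, relatively compact open set.

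Suppose that, for some solution, the points $t_a$, $a\in T$, are at distance at least $R$ from all the other $t_b$ and $z_k$. Then $(\chi,\al_T)=\partial_T\Phi=O(1/R)$, so $R$ is bounded. Hence, throughout the spectrum, each $t_a$ is within a bounded distance of some $\zeta_P$. For small $\tau\neq0$ and $r\geq0$, the function
$$p^P_{i,r}=\sum_{i(a)=i,\ t_a\text{ near }\zeta_P}(t_a-\zeta_P)^r$$
is therefore holomorphic near the spectrum, and it defines an operator on $\CF$.

\begin{lem}\label{le:petal}
The operator $p^P_{i,r}$ extends holomorphically, in all parameters, across $\tau=0$. There it equals the operator $p_{i,r}$ for the points $(w_k)_{k\in P}$, acting on the factors in $P$.
\end{lem}

\begin{proof}
Suppose first that the data are generic. A choice of a nondegenerate solution in each petal deforms to a solution for small $\tau$, and its Bethe vector tends to the tensor product of the Bethe vectors. These products form a basis, so the lemma holds on an open set of data. The Laurent coefficients of $p^P_{i,r}$ in $\tau$ are holomorphic in the data, so it holds everywhere.
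\end{proof}

\section{The Bethe scheme}\label{se:scheme}

From now on $\la_k\in\Lambda_+$.

\subsection{Reproduction in families}
\begin{defn}
Let $D\subset\C$ be a disc and $Y$ a metrizable space. A \emph{Bethe family} on $D$ over $Y$ is a family of functions
$$\xi(x)=\varphi(x)+\sum_k\frac{\la_k}{x-z_k}-\sum_i\al_i\frac{y_i'(x)}{y_i(x)}$$
with the following properties. The $z_k$ are continuous on $Y$. The functions $\varphi$ and $y_i$ are continuous on $D\times Y$ and holomorphic in $x$, and no $y_i$ vanishes identically in $x$. Over a dense subset of $Y$ the members are \emph{regular}: the zeros of $\prod y_i$ are simple and differ from the $z_k$, and $(\al_i,\xi)$ has zero constant term at each zero of $y_i$.

The family is \emph{holomorphic} if $Y$ is a reduced analytic space and all these functions are holomorphic.
\end{defn}

We always work near a base point $o\in Y$. Fix $i$ and put
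$$F=e^{\int\langle\varphi,\al_i^\vee\rangle dx}\prod_k(x-z_k)^{\langle\la_k,\al_i^\vee\rangle}\prod_jy_j^{-\langle\al_j,\al_i^\vee\rangle},\qquad\text{so that}\quad F'/F=\langle\xi,\al_i^\vee\rangle .$$
The next lemma is the reproduction procedure of \cite{MV1}, with parameters.

\begin{lem}\label{le:repro}
The function $F$ has a meromorphic primitive $G$ such that $y_iG$ is continuous on $D\times Y$ and holomorphic in $x$. Replacing $y_i$ by $y_i\cdot(G+q)$, for $q\in\C$, gives a Bethe family
$$\tilde\xi=\xi-\al_i\frac{F}{G+q}$$
over $Y\times\C$. It is holomorphic if the original family is.
\end{lem}

\begin{proof}
Integrate from a point where $y_i\neq0$. For a regular member, the only poles of $F$ are double poles at the zeros of $y_i$. They have no residue, so $y_iG$ is holomorphic. On a circle avoiding the zeros of $y_i$, the function $y_iG$ depends continuously (or holomorphically) on the point of $Y$. The Cauchy formula extends the assertion from the regular members to all members.

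Take a regular member. For all but countably many $q$, the zeros of $G+q$ are simple and avoid the $z_k$ and the zeros of the $y_j$. The new function $F$ is $F/(G+q)^2=-(1/(G+q))'$. It has no residues, which gives the equations of colour $i$. At a zero of $y_j$ with $j\neq i$, the equation changes by $(\al_j,\al_i)F/(G+q)$. This is zero, since $F$ vanishes there when $(\al_j,\al_i)\neq0$.
\end{proof}

\begin{cor}\label{co:descent}
Given $x_0\in D$, finitely many reproductions make the residue at $x_0$ of the member over $o$ dominant.
\end{cor}

\begin{proof}
If the residue pairs with $\al_i^\vee$ to $-d<0$, then $F$ has a pole of order $d$. Hence $d\geq2$, and $G$ has a pole of order $d-1$. So reproduction lowers the order of vanishing of $y_i$ at $x_0$. This cannot go on indefinitely.
\end{proof}

\begin{lem}\label{le:bounded}
Consider a sequence of regular members on discs exhausting $\C$, where $y\in\BA^\beta$ and all its points $t_a$ lie in the disc. Suppose that the $z_k$ are bounded, that $\varphi\to0$ locally uniformly, and that $t_a\varphi(t_a)\to0$ for all $a$. If $\mu=\sum\la_k-\beta$ is dominant, then the $t_a$ are bounded.
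\end{lem}

\begin{proof}
Pass to a subsequence along which $t_a\to\infty$ for $a\in T$, while the other $t_a$ and the $z_k$ converge. Put $\nu=\mu+\al_T$. Multiply the equation for $t_a$ by $t_a$ and sum over $T$. In the limit we get $c(\nu)=c(\mu)$.

The limit $\eta$ of the fields has $\varphi=0$ and polynomial $y_i$, and $\eta=\nu/x+O(x^{-2})$ at infinity. It is a member of a Bethe family on every disc. If $\langle\nu,\al_i^\vee\rangle=-d<0$, then $F$ is rational of degree $-d$ and has a rational primitive. So $d\geq2$, and one primitive has degree $1-d$. Reproduction with this primitive lowers $\deg y_i$ and preserves the stated properties of $\eta$. It replaces $\nu$ by $\nu+(d-1)\al_i$, which has the same value of $c$.

After finitely many steps we reach a dominant $\nu^+\geq\nu\geq\mu$ with $c(\nu^+)=c(\mu)$. By \eqref{eq:c}, $\nu^+=\mu$. Hence $T=\emptyset$.
\end{proof}

Every covector on $\BA^\beta$ is uniquely of the form $\sum_a(\al_a,\varphi(t_a))\,dt_a$, where $\varphi=\sum\varphi_i\omega_i$ and $\varphi_i$ is a polynomial of degree less than $m_i$. Thus $\CL$ carries a tautological holomorphic Bethe family. In particular, a point of $\Sigma_\chi(\uz)$ can be approximated by regular members for which $\varphi-\chi$ is an arbitrarily small polynomial. So Lemma \ref{le:bounded} applies to sequences of points of Bethe schemes as well.

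\subsection{Smoothness}
\begin{thm}\label{th:smooth}
The variety $\CL$ is smooth.
\end{thm}

\begin{proof}
Since $\dim\CL=m$, it suffices to show that the Zariski tangent space at each point $o$ is isotropic. For a tangent vector $\delta$, the function $\delta\xi$ has the rational primitive $\psi=\int\delta\varphi\,dx-\sum\al_i\,\delta y_i/y_i$. The Liouville form takes the value $-\sum_i\sum\Res\,(\al_i,\varphi)\,\delta y_i/y_i$ on $\delta$. Differentiating, we find that the symplectic pairing of $\delta_1$ and $\delta_2$ is, up to sign,
$$\sum_{x_0\in\C}\Res_{x_0}(\psi_1,\psi_2').$$
We show that each term vanishes. The terms do not depend on the choice of primitives.

First, reproduction does not change $\Res_{x_0}(\psi_1,\psi_2')$. Extend $\delta$ by $\delta q=0$ and absorb $q$ into $G$. Put $g=\delta G/G$ and $f=\delta F/F$, and choose $\psi$ so that $\langle\psi,\al_i^\vee\rangle=f$. Then $\tilde\psi=\psi-\al_ig$, and $\delta F=(gG)'$ gives $f-g=g'G/F$. Up to the factor $(\al_i,\al_i)/2$, the residue changes by
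$$\Res_{x_0}(2g_1g_2'-g_1f_2'-f_1g_2')=\Res_{x_0}\bigl(g_1'(f_2-g_2)-g_2'(f_1-g_1)\bigr)=0 .$$

By Corollary \ref{co:descent}, we may therefore assume that the residue $\la-\gamma$ of $\xi$ at $x_0$ is dominant. Here $\la$ and $\gamma$ are as in Lemma \ref{le:cluster}. Since $\xi$ is a limit of regular members, the computation in that lemma gives $c(\la-\gamma)=c(\la)$. So $\gamma=0$ by \eqref{eq:c}. Then no $y_i$ vanishes at $x_0$, both $\psi_1$ and $\psi_2$ are holomorphic there, and the residue is zero.
\end{proof}

\section{Cyclicity and simple spectrum}\label{se:cyclic}

\subsection{Auxiliary points}
Choose $|I|$ real weights $\theta$ such that the matrix of numbers $(\theta,\al_i)$ is invertible and has positive entries. We add \emph{auxiliary points} $z'_l$ carrying Verma modules $M(s_l\theta_l)$, where $s_l\in\C$ and each $\theta$ is used at least $m$ times. Put
$$W=\Bigl(V(\ul)\otimes\bigotimes_lM(s_l\theta_l)\Bigr)[\beta].$$
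The kernel of $\CF\to W$ is independent of $s$, and for generic $s$ it is the radical of $S$. So $\CO(\BA^\beta)$ acts on $W$ for all $s$.

Let $U\subset\BA^\beta$ be the set of divisors avoiding the $z'_l$. If $s_l$ is generic, or small and nonzero, then $c(s_l\theta_l-\gamma)\neq c(s_l\theta_l)$ for $0<\gamma\leq\beta$. In that case $S$ is nondegenerate on $M(s_l\theta_l)$ in depths at most $\beta$. Lemma \ref{le:props}(1) now gives the following.

\begin{lem}\label{le:radical}
Suppose each $s_l$ is small or generic. Then $S$ is nondegenerate on the generalized eigenspace in $W$ of any $y\in U$. For $s=0$, this space projects isomorphically to the generalized eigenspace of $y$ in $V(\ul)[\beta]$.
\end{lem}

Let $\Pi$ be the space of parameters $(\uz,\uz',\chi,s)$ with all points distinct. Let $Z$ be the closure of the set of solutions in the space of pairs $(y,\text{parameter})$ with $y\in U$.

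\begin{lem}\label{le:Z}
The variety $Z$ is smooth and irreducible of dimension $\dim\Pi$. Its fibre over a parameter with $s=0$ is $\Sigma_\chi(\uz)\cap U$. If $(\uz,\uz',\chi)$ is restricted to a submanifold, the preimage in $Z$ is still smooth, and solutions are dense in it.
\end{lem}

\begin{proof}
The auxiliary points contribute the covector given by $\varphi=\sum s_l\theta_l/(x-z_l')$. Any $m$ of the functions $1/(x-z_l')$ span $\C[x]/(y_i)$, so every covector at $y\in U$ arises from some $s$. Hence the solutions form an affine bundle over an irreducible base, of total dimension $\dim\Pi$.

Near a given divisor, $\BA^\beta$ is a product over the points of its support. Correspondingly, $\Phi$ is a sum of one-point master functions (of weight $0$ at unmarked points) and of a function holomorphic in $y$ and the parameters. So $Z$ is locally the preimage of a product of varieties $\CL$, under a map which is a submersion already in the variables $(y,s)$. The remaining claims follow from Theorem \ref{th:smooth}.
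\end{proof}

\subsection{The inhomogeneous case}
\begin{prop}\label{pr:line}
Restrict to nonresonant $\chi$, and regard $W\otimes\CO(\Pi)$ and $W^*\otimes\CO(\Pi)$ as sheaves on $\BA^\beta\times\Pi$. Over the locus $y\in U$, both are line bundles on $Z$. For any fixed $(\uz,\uz',\chi)$ and generic $s$, all solutions are nondegenerate and their Bethe vectors form a basis of $W$.
\end{prop}

\begin{proof}
Both sheaves are finite and free over $\Pi$. So they are Cohen--Macaulay, and every component of their common support dominates $\Pi$. The main point is to show that the general divisor in a component is simple.

By Lemma \ref{le:cluster}(1), this divisor avoids the $z'_l$. Write it as
$$\sum_k\gamma'_k\cdot z_k+\sum_j\gamma_j\cdot x_j,$$
where the $x_j$ are distinct unmarked points and $\gamma_j\neq0$. The $x_j$ satisfy the equations of Lemma \ref{le:cluster}(2). These equations are linear and independent in $s$, so they define an irreducible variety of dimension $\dim\Pi$. Therefore \emph{every} divisor of this type which satisfies them lies in the spectrum.

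Now move all the marked and auxiliary points apart, each in its own petal. Take all $s_l\neq0$ and put $\nu_j=s_j\theta_j$. By the implicit function theorem, we can solve the equations with
$$x_j-z_j'\longrightarrow-(\nu_j,\gamma_j)/(\chi,\gamma_j).$$
Lemma \ref{le:petal} has two consequences. The first is that $\la_k-\gamma_k'$ is a weight of $V(\la_k)$. Since $c(\la_k-\gamma_k')=c(\la_k)$, we get $\gamma'_k=0$.

For the second, write $\gamma=\gamma_j$ and $\nu=\nu_j$. By \eqref{eq:dyn}, for every nonresonant $\chi$, the operator $\sum_\al\frac{(h,\al)}{(\chi,\al)}K_\al$ on $M(\nu)[\gamma]$ has the eigenvalue $(h,\gamma)(\nu,\gamma)/(\chi,\gamma)$. Let $\chi$ tend to a general point of the hyperplane $(\chi,\gamma)=0$. We find that $(\nu,\gamma)\ne0$ is an eigenvalue of the sum of the $K_\al$ with $\al$ proportional to $\gamma$.

Since $c(-\gamma)=0$, we have $(\gamma,\gamma)>0$. So there is exactly one such $\al$, it is real, and $\gamma=k\al$. By $\mathfrak{sl}_2$ theory, the eigenvalues of $K_\al$ on $M(\nu)[\gamma]$ have the form
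$$d\,(\nu-k\al,\al)+\tfrac12d(d+1)(\al,\al),\qquad d\in\Z_{\geq0}.$$
One of these equals $k(\nu,\al)$ for generic $s_j$. This forces $d=k$, and then $k=1$. Thus $\gamma$ is a real root with $\langle\rho,\gamma^\vee\rangle=1$, that is, a simple root.

Hence the support is the closure of $Z$. By generic smoothness, a general point of $Z$ is a nondegenerate solution. There both sheaves have length one, by Lemma \ref{le:cluster}(3). They have no embedded components, so they are $\CO_Z$-modules. A maximal Cohen--Macaulay module on a smooth variety is locally free, which proves the first assertion.

Finally, fix $(\uz,\uz',\chi)$. For generic $s$, the spectrum lies in $U$ by Lemma \ref{le:cluster}(1), and the fibre of $Z$ consists of nondegenerate solutions by Lemma \ref{le:Z}. Their Bethe vectors are nonzero by Lemma \ref{le:norm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Bethe}(1)]
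The statement is local on $\BA^\beta$. Given $y$, choose auxiliary points with $y\in U$ and set $s=0$. Then apply Lemmas \ref{le:radical} and \ref{le:Z} and Proposition \ref{pr:line}.
\end{proof}

\subsection{The homogeneous case}
Given a nonzero vector-valued meromorphic function on a manifold, we can locally rescale it so that its coordinates are holomorphic and have no common factor. We call the result its \emph{primitive multiple}. It is unique up to a unit.

\begin{proof}[Proof of Theorem \ref{th:Bethe}(2)]
By Lemma \ref{le:bounded}, the affine scheme $\Sigma_0(\uz)$ is bounded, hence finite. Let $d$ be its length. Choose auxiliary points avoiding its divisors, and a nonresonant $\chi$. Restrict $Z$ to the parameters $(\uz,\uz',\eps\chi,s)$, with $(\eps,s)$ near $0$. By Lemma \ref{le:Z}, a neighbourhood $Y$ of $\Sigma_0(\uz)$ is smooth. Its projection $\pi$ to the space of pairs $(\eps,s)$ is finite and flat of degree $d$.

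Let $\hat u$ be the primitive multiple of $u$ on $Y$. It defines a map of vector bundles
$$\iota:(\pi_*\CO_Y)^*\to W\otimes\CO .$$
We claim that $\iota^*S$ is everywhere nondegenerate.

Where $\eps\neq0$, pairing with $\hat u$ maps the line bundle $W^*$ of Proposition \ref{pr:line} to $\CO_Y$. Its image is a locally principal ideal with no zeros in codimension one, so the map is an isomorphism. Thus $\iota$ identifies each fibre with a sum of generalized eigenspaces, and Lemma \ref{le:radical} applies. Where $\eps=0$ and $s$ is generic, the fibre of $\pi$ consists of nondegenerate solutions by Lemma \ref{le:Z}, and Lemma \ref{le:norm} applies. So the holomorphic function $\det\iota^*S$ can vanish only in codimension two. Hence it vanishes nowhere.

At $s=0$ the form $S$ factors through $V(\ul)$. So at $(\eps,s)=0$ we obtain an injection
$$\CO(\Sigma_0(\uz))^*\to V(\ul)[\beta].$$
By \eqref{eq:eu} and Lemma \ref{le:Z}, $e_i\hat u$ vanishes on the reduced subspace $Y\cap\{\eps=0\}$. So the image lies in $V(\ul)^\mu$.

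It remains to show that $d\geq\dim V(\ul)^\mu$. Consider the points of the spectrum of $\CA_\chi(\eps\uz)$ which tend to $\beta\cdot0$ as $\eps\to0$. By Lemma \ref{le:props}(2), their total multiplicity is at least $\dim V(\ul)^\mu$. After rescaling by \eqref{eq:scale}, they become points of $\Sigma_{\eps\chi}(\uz)$ with $\eps t_a\to0$. By Lemma \ref{le:bounded} these are bounded, so they approach $\Sigma_0(\uz)$. Their total multiplicity is therefore at most $d$.

Thus $V(\ul)^\mu\cong\CO(\Sigma_0(\uz))^*$, and this defines the action. The module is free of rank one because $\Sigma_0(\uz)$ is a local complete intersection, by Theorem \ref{th:smooth}.
\end{proof}

The proof also gives the following description.

\begin{cor}\label{co:limit}
For $\uz=0$, the generalized eigenspace of $\beta\cdot0$ in $V(\ul)[\beta]$ is $V(\ul)^\mu$. For distinct $z_k$, the homogeneous operator $p_{i,r}$ is the limit as $\eps\to0$ of $\eps^{-r}p_{i,r}(\eps\uz,\chi)$ on the spectral subspace which deforms $V(\ul)^\mu$.
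\end{cor}

This description does not involve the auxiliary points, and the description by $\hat u|_{\eps=0}$ does not involve $\chi$. So $\CA(\uz)$ depends on neither. It is unchanged by affine transformations of $\uz$, and it is equivariant under permutations of the factors.

\begin{proof}[Proof of Theorem \ref{th:Bethe}(3)]
For real parameters, the $p_{i,r}$ are real and symmetric for a positive definite form. In the homogeneous case this follows from Corollary \ref{co:limit}. So they are diagonalizable with real eigenvalues, and the claim follows from (1) and (2).
\end{proof}

\begin{prop}\label{pr:compare}
For real $\uz$, the eigenlines of $\CA(\uz)$ are eigenlines of the Gaudin Hamiltonians $\sum_{l\neq k}\Omega^{(kl)}/(z_k-z_l)$. If $\fg$ is semisimple, they are the eigenlines of the Gaudin algebra of \cite{HKRW}.
\end{prop}

\begin{proof}
For $\chi=0$ and arbitrary highest weights, Bethe vectors are eigenvectors of the Gaudin Hamiltonians \cite{RV}. For semisimple $\fg$ they are eigenvectors of the whole Gaudin algebra \cite{FFR}. Apply this to the points $(\uz,\uz')$. By continuity, the same holds for $\hat u$ on $Y\cap\{\eps=0\}$. Now set $s=0$ and pass to the trivial quotients of the auxiliary factors, on which these operators become those for $\uz$. The last claim follows since the Gaudin algebra has simple spectrum \cite{R2}.
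\end{proof}

\section{Bethe algebras and coverings of moduli spaces}\label{se:cover}

From now on $\chi$ is real and $(\chi,\al_i)>0$ for all $i$. As generators of $\CA_\chi(\uz)$ we use the moments of the field,
$$M_{h,r}=\sum_k(h,\la_k)z_k^r-\sum_i(h,\al_i)p_{i,r}=\frac1{2\pi\sqrt{-1}}\oint x^r(h,\xi)\,dx .$$
We write $M^0_{h,r}$ for the same elements of $\CA(\uz)$, and regard them as $\fg$-endomorphisms of $V(\ul)$.

\subsection{Gluing}
Let $J\subset\{1,\dots,n\}$. Put $z_k=\eps w_k$ for $k\in J$, where the $w_k$ are real and distinct. Fix the other marked points and a set of auxiliary points, all distinct and nonzero, and let $s$ be generic. For dominant $\mu$, the \emph{outer problem} is obtained by replacing the factors in $J$ by $V(\mu)$, placed at $0$.

Let $y'\in\Sigma_0(\uw)$ have eigenline $E\subset V(\ul_J)^\mu$, and let $t''$ be a solution of the outer problem, the total depth being $\beta$. By Theorem \ref{th:Bethe} and Proposition \ref{pr:line}, $W$ is the direct sum of the lines $E\otimes u(t'')$ obtained in this way.

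\begin{lem}\label{le:glue}
There is a holomorphic family of eigenvectors $v(\eps)\in W$ such that $v(0)$ spans $E\otimes u(t'')$. Its eigenvalue is the sum of a divisor tending to $t''$ and a divisor which, in the coordinate $x/\eps$, tends to $y'$.
\end{lem}

\begin{proof}
Add further auxiliary points $\eps w'_l$, with small parameters $s'$, where the $w_l'$ avoid $y'$. Write the variables belonging to $y'$ as $t_a=\eps t'_a$, $a\in A'$. In the coordinates $(t',t'')$, the Bethe equations are those of the two separate problems, perturbed by a holomorphic one-form which vanishes at $(\eps,s')=0$. The point $y'$ is reduced, so $\CL$ meets the zero section transversally there. The solution $t''$ is nondegenerate. Hence $(y',t'')$ deforms uniquely and holomorphically in $(\eps,s')$, and for $\eps\neq0$ it gives a reduced point of a fibre of $Z$.

By Lemma \ref{le:Z}, the inner divisor is simple for $\eps=0$ and generic $s'$. Near such a point $\eps^{|A'|}u$ is holomorphic. The terms which survive at $\eps=0$ are those in which the letters of $A'$ form final segments of the words indexed by $J$. By the coproduct formula for $b$, their sum is $R\,u(t')$. Here $u(t')$ is the inner weight function, and $R$ is the linear map, holomorphic in $s'$, given by
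$$Rv=\sum_{T\subset A\setminus A'}b(t''_T;0)\,v\otimes u(t''_{A\setminus(A'\cup T)}).$$

Let $\hat u(\eps,s')$ be the primitive multiple of $\eps^{|A'|}u$. For $\eps\ne0$ it spans the one-dimensional generalized eigenspace given by Proposition \ref{pr:line}. So $S(\hat u,\hat u)\neq0$ there, by Lemma \ref{le:radical}. For $\eps=0$ and generic $s'$, the square of $\eps^{|A'|}u$ is the Hessian in the coordinates $(t',t'')$, which is nonzero by transversality. Hence $S(\hat u,\hat u)$ vanishes nowhere.

Let $v(\eps)$ be the image of $\hat u(\eps,0)$ in $W$. It is nonzero. On $\eps=0$, the vector $\hat u$ is proportional to $R$ applied to the primitive multiple of $u(t')$. At $s'=0$ the image of the latter vector in $W$ spans $E\otimes u(t'')$, by the proof of Theorem \ref{th:Bethe}(2).
\end{proof}

\begin{cor}\label{co:fusion}
Suppose that the points $z_k$, $k\in J$, coincide. Then $M_{h,r}$ acts on
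$$V(\ul)=\bigoplus_\mu V(\ul_J)^\mu\otimes\Bigl(V(\mu)\otimes\bigotimes_{k\notin J}V(\la_k)\Bigr)$$
as $1\otimes M_{h,r}$.
\end{cor}

\begin{proof}
Lemma \ref{le:glue} proves the same statement for $W$ when the remaining parameters are generic. Both sides are polynomial in these parameters.
\end{proof}

We call the right side the \emph{fused} operator. The corollary can be applied to several groups of coinciding points in turn.

\subsection{Rescaling}
\begin{lem}\label{le:divide}
Let $X$ be a holomorphic endomorphism of a vector bundle near a real point of $\C^N$, and let $\eps$ be a coordinate. Suppose that the bundle is real, with a form which is positive definite at real points. Suppose that, at a dense set of real points, $X$ is diagonal in a real orthogonal basis with eigenvalues $O(\eps^r)$. Then $\eps^{-r}X$ is holomorphic.
\end{lem}

\begin{proof}
At real points the norm of $X$ is $O(\eps^r)$. So its first $r$ Taylor coefficients in $\eps$ vanish at real points, and hence identically.
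\end{proof}

\begin{lem}\label{le:homfusion}
Let configurations $\uw$ of distinct real points tend to any $\uw^0\in\R^n$. Then $M^0_{h,r}(\uw)$ tends to the fused homogeneous operator at $\uw^0$.
\end{lem}

\begin{proof}
Consider $\CA_\chi(\eps\uw)$ for $(\eps,\uw)$ near $(0,\uw^0)$. By Corollary \ref{co:limit}, the space $V(\ul)^\mu$ at $\eps=0$ extends to a spectral subbundle. On it the $t_a$ are $O(\eps)$, by Lemma \ref{le:bounded}. So $\eps^{-r}M_{h,r}$ is holomorphic on it, by Lemma \ref{le:divide}. Compute the value at $(0,\uw^0)$ in two ways. Setting $\eps=0$ first gives $\lim M^0_{h,r}(\uw)$. Setting $\uw=\uw^0$ first gives the fused operator, by Corollaries \ref{co:fusion} and \ref{co:limit}.
\end{proof}

\subsection{Limits of eigenlines}
Take a rooted forest with leaves $1,\dots,n$. Its roots are called petals. Every other internal vertex has at least two children, and is named by the set $J$ of leaves above it. Write $J^+$ for the parent of $J$. We attach real affine coordinates to the petals and to the vertices $J$ by
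$$x_P=x-\zeta_P,\qquad x_{J^+}=a_J+\eps_Jx_J,$$
and we let $a_k$ be the value of $z_k$ in the coordinate of its parent.

A sequence of configurations of distinct real points \emph{degenerates} according to the forest if all differences $\zeta_P-\zeta_{P'}$ tend to infinity, all $\eps_J$ tend to $0$, and the $a_J$ and $a_k$ converge, with distinct limits for the children of any one vertex.

Choose a dominant weight at each vertex $J$. At each $J$, choose an eigenline of the homogeneous Bethe algebra for the weights and limiting positions of its children. At each petal, choose an eigenline of the inhomogeneous algebra in the same way. Composing these gives a line in $V(\ul)$, which we call a \emph{product line}. Each weight space is a direct sum of product lines.

\begin{thm}\label{th:limits}
Along a degenerating sequence, the set of eigenlines of $\CA_\chi(\uz)$ in $V(\ul)[\beta]$ converges to the set of product lines.
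\end{thm}

The difficulty is that the divisor at $J^+$ may meet the node $a_J$. In that case some $t_a$ lie at intermediate scales. We remove them by reproduction.

\begin{proof}
The eigenlines are mutually orthogonal, so it suffices to show that every limit of eigenlines is a product line. Eigenlines form a semialgebraic set. By the curve selection lemma, we may assume that the $\zeta_P$ are real meromorphic functions of a parameter $\tau\to0$. We treat $\tau$ and all the $a_k,a_J,\eps_J$ as independent complex coordinates.

\smallskip\noindent\textbf{Step 1: the spectral cover.}
Add real auxiliary points, forming a new petal, and include $s$ among the coordinates. Let $o$ be the limiting parameter, with $s=0$. By Lemma \ref{le:petal}, the operators $p^P_{i,r}$ on $W$ are holomorphic near $o$.

Let $\CW$ be the spectral subbundle on which the new petal has depth zero. At $\tau=0$ it is $V(\ul)[\beta]$ tensored with the auxiliary highest weight vectors. So $S$ is positive definite on $\CW$ at real points near $o$. For $s=0$, the projection identifies $\CW$ with $V(\ul)[\beta]$.

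Let $\mathcal R$ be the sheaf of endomorphisms of $\CW$ which commute with all the $p^P_{i,r}$. By Proposition \ref{pr:line}, at a general point it consists of the operators diagonal in the basis of Bethe vectors. So $\mathcal R$ is commutative, reduced and torsion free. It is the sheaf of functions on an analytic space $Y$, finite over the parameter space, in which solutions are dense. We work near each of the finitely many points of $Y$ over $o$.

For an original petal $P$, the field $\xi$, written in the coordinate $x_P$, is a holomorphic Bethe family $\xi_P$ over $Y$ on any disc. The other petals contribute to $\varphi$.

\smallskip\noindent\textbf{Step 2: operators at the other vertices.}
We construct a holomorphic Bethe family $\xi_J$ in the coordinate $x_J$ from $\xi_{J^+}$. Use Corollary \ref{co:descent} to make the residue at $a_J$ dominant over $o$. Each reproduction adds a coordinate $q$, with base value $0$, to the parameter space and to $Y$. The description of $\mathcal R$ as a commutant is unaffected.

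Restrict to a small disc about $a_J$, and use Weierstrass preparation to make the $y_i$ monic polynomials whose roots all tend to $a_J$. By Lemma \ref{le:bounded}, applied in the coordinate $x_J$, these roots are $a_J+O(\eps_J)$. By Lemma \ref{le:divide}, their power sums in the coordinate $x_J$ lie in $\mathcal R$. So rescaling gives a holomorphic Bethe family $\xi_J$ on any disc. Let $X^J_{h,r}\in\mathcal R$ be its moments on a large circle.

\smallskip\noindent\textbf{Step 3: their boundary values.}
Take a general real point of the divisor $\eps_J=0$, and let $\uw=(x_J(z_k))_{k\in J}$. We claim that at this point $X^J_{h,r}$ is $M^0_{h,r}(\uw)$, acting on the factors in $J$.

Vary only $\eps=\eps_J$, and use the coordinate $x=x_{J^+}-a_J$. Lemma \ref{le:glue} provides a basis of $\CW$ consisting of eigenvectors $v(\eps)$. Their eigenvalues are distinct for small $\eps\neq0$, so each defines an arc in $Y$. Along the arc, the original field satisfies
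\begin{equation}\label{eq:annulus}
\xi(x)=\frac\mu x+O\Bigl(1+\frac{|\eps|}{|x|^2}\Bigr)\qquad\text{for }R|\eps|\leq|x|\leq r_0,
\end{equation}
where $\mu$ is dominant, $R$ is large and $r_0$ is small.

Consider a reproduction of a field satisfying \eqref{eq:annulus}. Since $\langle\mu,\al_i^\vee\rangle\geq0$, the function $F$ is uniformly bounded on the annulus. At $\eps=0$ the primitive $G$ is holomorphic at $0$; let $g_0$ be its value there. Integrating inwards from $|x|=r_0$ shows that $G$ is uniformly close to $g_0$ on the annulus, once $r_0$ and $\eps$ are small. At a general point $q\neq-g_0$, so $F/(G+q)$ is bounded. Thus the field changes by $O(1)$, and \eqref{eq:annulus} persists.

The family $\xi_J$ comes from $\xi$ by finitely many reproductions, followed by rescaling. So $\xi_J(x_J)-\eps\xi(\eps x_J)\to0$ on a large circle. Hence $X^J_{h,r}$ acts on $v(0)$ by the moment of the homogeneous field of $y'$. This proves the claim.

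\smallskip\noindent\textbf{Step 4: conclusion.}
By Step 3 and Lemma \ref{le:homfusion}, the $X^J_{h,r}(o)$ are the fused homogeneous operators at the vertex $J$. The case $r=0$ records the weight at $J$. By Lemma \ref{le:petal} and Corollary \ref{co:fusion}, the $p^P_{i,r}(o)$ generate the fused inhomogeneous algebra at $P$ and record the weight at $P$. By Theorem \ref{th:Bethe}, the joint eigenspaces of all these operators are the product lines.

At the configurations in our sequence, with $s=0$ and all $q=0$, these operators commute with $\CA_\chi(\uz)$. So they preserve its eigenlines. By continuity, a limit of eigenlines is a product line.
\end{proof}

\subsection{The covering}\label{ss:cover}
\begin{proof}[Proof of Theorem \ref{th:main}(1)]
A point of $\CM_{n+1}(\R)$ determines a tree, with a real configuration at each internal vertex. Define the fibre of $\CE(\ul)^\mu$ over it to be the set of lines obtained by composing homogeneous eigenlines along the tree. They are mutually orthogonal and span $V(\ul)^\mu$.

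Let interior points $\uz$ tend to the given point. Apply Theorem \ref{th:limits} to $\eps\uz$, with $\eps\to0$ sufficiently fast, and keep the lines which tend to singular vectors. By Corollary \ref{co:limit}, the eigenlines of $\CA(\uz)$ converge to the lines just defined. Interior points are dense, so these sets of lines vary continuously over all of $\CM_{n+1}(\R)$. Hence they form a covering.

Composition of lines identifies the restriction of this covering to a boundary stratum with the union, over intermediate weights, of products of smaller coverings. These identifications are associative and compatible with permutations of the factors. This is the definition of an operadic covering.
\end{proof}

By \cite[\S4]{HKRW}, we obtain a coboundary category $\cC(\CE)$. Its objects are $\Lambda_+$-graded sets, with
$$(N\otimes N')_\nu=\bigsqcup_{\la,\mu}\CE(\la,\mu)^\nu\times N_\la\times N'_\mu .$$
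The associator is transport through the interval $z_1<z_2<z_3$ of $\CM_4(\R)$, and the commutor is the flip of tensor factors. The verification of the axioms in \cite{HKRW} does not use finiteness of the objects.

\section{Two uniqueness results for crystals}\label{se:crystals}

\subsection{Splitting an element}
All crystals below are seminormal. We use Kashiwara's convention \cite{Kas}, which is opposite to that of \cite{HKRW}. Thus $f_i$ acts on the first factor of $b\otimes b'$ exactly when $\varphi_i(b)>\eps_i(b')$, and
\begin{equation}\label{eq:eps}
\eps_i(b\otimes b')=\max\bigl(\eps_i(b),\ \eps_i(b')-\langle\wt b,\al_i^\vee\rangle\bigr).
\end{equation}
Recall that $B(\la)$ is generated from $b_\la$ by the $f_i$, and that $B(\la)\otimes B(\mu)$ decomposes as $V(\la)\otimes V(\mu)$ does. Its highest weight elements have the form $b_\la\otimes b$. The component of $b_\la\otimes b_\mu$ is the \emph{Cartan component}. It contains every $b\otimes b_\mu$, because $b\mapsto b\otimes b_\mu$ commutes with the $e_i$.

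The \emph{height} of an element of depth $\sum m_i\al_i$ is $\sum m_i$. A dominant weight $\la$ is \emph{regular} if $\la-\rho$ is dominant.

\begin{lem}\label{le:split}
Let $\la$ be regular, and let $b\in B(\la)$ have height $d\geq2$. Then, for some $j$, the image of $b$ in $B(\omega_j)\otimes B(\la-\omega_j)$ is $b'\otimes b''$ with both factors of height less than $d$.
\end{lem}

\begin{proof}
Write $b=f_{i_d}\cdots f_{i_1}b_\la$. If $j$ occurs in this word, then $b'$ has positive height: the first $f_j$ to be applied acts on the first factor, unless an earlier operator has done so. If some letter differs from $i_1$, take it as $j$. Then $f_{i_1}$ acts on the second factor. Otherwise take $j=i_1$. Then the second $f_j$ acts on the second factor.
\end{proof}

\subsection{Recognizing the crystals $B(\la)$}
\begin{thm}\label{th:recognize}
For each $\la\in\Lambda_+$, let $E(\la)$ be a seminormal crystal with the character of $V(\la)$. Suppose that every $E(\la)\otimes E(\mu)$ is isomorphic to a disjoint union of crystals $E(\nu)$. Then $E(\la)\cong B(\la)$ for all $\la$.
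\end{thm}

\begin{proof}
By induction on $d$, we construct weight-preserving bijections $B(\la)\to E(\la)$ in heights at most $d$ which commute with the $e_i$. Such bijections preserve $\eps_i$ and $\varphi_i$. They are compatible with the embeddings of Cartan components, since $B(\la)$ is generated by $b_\la$. For $d\leq1$ they exist by seminormality. Let $d\geq2$, and fix a depth $\beta$ of height $d$.

Suppose first that $\la$ is regular, and let $b\in B(\la)$ have depth $\beta$. Split it as in Lemma \ref{le:split}. By induction, $b'\otimes b''$ defines an element $\psi(b)$ of $E(\omega_j)\otimes E(\la-\omega_j)$, and $e_i\psi(b)$ corresponds to $e_ib$ for every $i$. Some $e_ib$ is nonzero. Hence $\psi(b)$ lies in the Cartan component $E(\la)$, and $\psi(b)\in E(\la)$ determines $b$. Since the characters agree, $\psi$ is bijective in depth $\beta$.

Now let $\mu$ be arbitrary. Choose $\la$ such that $\la-\gamma$ is regular for all $0\leq\gamma\leq\beta$. By the regular case, the number of highest weight elements of depth $\beta$ in $E(\mu)\otimes E(\la)$ is the multiplicity of $E(\la+\mu-\beta)$. By characters, this is the corresponding number for $B(\mu)\otimes B(\la)$. By the regular case again, the elements $b_\mu\otimes b$ already account for this number.

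It follows that $E(\mu)$ has no highest weight element $b$ of depth $\beta$, since $b\otimes b_\la$ would be a further one. So the map $b\mapsto b\otimes b_\la$ embeds $E(\mu)$ in $E(\mu+\la)$ in heights at most $d$, commuting with the $e_i$. Its image in height $d$ consists of the elements $f_i(b\otimes b_\la)$, where $b$ has height $d-1$ and $\varphi_i(b)>0$. The same description holds for $B(\mu)$. So the bijection for $\mu+\la$ restricts to one for $\mu$.
\end{proof}

\subsection{The commutor}
\begin{proof}[Proof of Theorem \ref{th:unique}]
Existence is Savage's theorem \cite{Sa}. Let $\sigma$ and $\sigma'$ be natural isomorphisms which both satisfy the cactus relation
$$(\sigma_{B_2,B_3}\otimes1)\circ\sigma_{B_1,B_2\otimes B_3}=(1\otimes\sigma_{B_1,B_2})\circ\sigma_{B_1\otimes B_2,B_3}.$$
For connected $B_1,B_2,B_3$, an element $x\in B_1\otimes B_2\otimes B_3$ determines four components
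$$C_{12}\subset B_1\otimes B_2,\quad C_{12,3}\subset C_{12}\otimes B_3,\quad C_{23}\subset B_2\otimes B_3,\quad C_{1,23}\subset B_1\otimes C_{23}.$$
By naturality, the relation at $x$ involves the commutor only on these. All the maps are injective, and a morphism from a connected crystal is determined by one value. So if $\sigma$ and $\sigma'$ agree on three of the four components, they agree on the fourth.

We prove that they agree on the component of a highest weight element $b_\la\otimes b$ of $B(\la)\otimes B(\mu)$, by induction on the height $d$ of $b$. We call $d$ the height of the component. For $d\leq1$ the component has multiplicity one, so there is nothing to prove.

Let $d\geq2$. If $\mu$ is regular, split $b$ by Lemma \ref{le:split} and take $x=b_\la\otimes b'\otimes b''$. This is a highest weight element. So $C_{12}$ and $C_{12,3}$ have the heights of $b'$ and $b''$, while $C_{23}$ has height $0$. Hence the commutors agree on $C_{1,23}$, which is the given component.

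For arbitrary $\mu$, take $x=b_\la\otimes b\otimes b_\rho$. Then $C_{12,3}$ and $C_{23}$ have height $0$, and $C_{1,23}\subset B(\la)\otimes B(\mu+\rho)$ is covered by the regular case. Hence the commutors agree on $C_{12}$.
\end{proof}

\section{The equivalence}\label{se:equiv}

\subsection{A monoidal functor to sets}
Transport eigenlines of $\CA_\chi(-r,0)$ from $r=\infty$ to $r=0$. By Theorem \ref{th:limits}, this gives a weight-preserving bijection
\begin{equation}\label{eq:phi}
\CE_\chi(\la)\times\CE_\chi(\mu)\longrightarrow\bigsqcup_\nu\CE(\la,\mu)^\nu\times\CE_\chi(\nu).
\end{equation}
For an object $N$ of $\cC(\CE)$, put $\CE_\chi(N)=\bigsqcup N_\nu\times\CE_\chi(\nu)$. Then \eqref{eq:phi} gives natural bijections $\CE_\chi(N)\times\CE_\chi(N')\to\CE_\chi(N\otimes N')$.

These are compatible with the associator. Indeed, the chamber $z_1<z_2<z_3$, modulo translations, has coordinates $z_2-z_1$ and $z_3-z_2$. Compactify it to a pentagon by blowing up the origin of $[0,\infty]^2$. By Theorem \ref{th:limits}, the eigenlines form a covering of this pentagon. Transport along four sides is given by \eqref{eq:phi}, and along the fifth by the associator. The pentagon is contractible, so $\CE_\chi$ is a monoidal functor.

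Thus any product of sets $\CE_\chi(\la_k)$ is divided into \emph{components}, each identified with some $\CE_\chi(\nu)$, and this can be computed with any bracketing.

By \eqref{eq:dyn}, the lines transported in \eqref{eq:phi} are eigenlines of
$$H(r)=K+r\,(\chi,\beta^{(1)}).$$

\subsection{Crystal structure on the eigenlines}
Fix $i$, and let $\Lambda^i$ be the set of dominant $\kappa$ with $\langle\kappa,\al_i^\vee\rangle=0$. Write $b_\kappa\in\CE_\chi(\kappa)$ for the highest weight line, spanned by $v_\kappa$. The \emph{top string} $T(\nu)\subset\CE_\chi(\nu)$ consists of the lines of depth $k\al_i$, for $0\leq k\leq\langle\nu,\al_i^\vee\rangle$. There is one for each $k$.

\begin{lem}\label{le:top}
Fix $\la$ and $\beta$. Let $\kappa\in\Lambda^i$ have $\langle\kappa,\al_j^\vee\rangle$ sufficiently large for $j\neq i$. Then an element of depth $\beta$ in $\CE_\chi(\kappa)\times\CE_\chi(\la)$ lies in the top string of its component if and only if its first entry is $b_\kappa$.
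\end{lem}

\begin{proof}
Let $(b_\kappa,b)$ lie in a component $\CE_\chi(\nu)$, at depth $\delta\leq\beta$. Let $v(r)$ be a real unit vector in the transported line, and let $h(r)$ be its eigenvalue for $H(r)$. Then $h'(r)=S(v(r),(\chi,\beta^{(1)})v(r))\geq0$.

The vector $v=v(\infty)$ lies in $v_\kappa\otimes V(\la)$, so $h(r)\,S(v(r),v)=S(v(r),Kv)$. Therefore
$$\tfrac12\bigl(c(\nu)-c(\nu-\delta)\bigr)=h(0)\leq h(\infty)=S(v,Kv)=\tfrac12\bigl(c(\la)-c(\la-\beta)\bigr).$$
Since $\nu-\delta=\kappa+\la-\beta$, this says that $2(\kappa,\delta)\leq c(\la)-c(\la-\beta+\delta)$. For large $\kappa$ it forces $\delta\in\Z\al_i$.

For the converse we count. The number of elements of depth $\beta$ in top strings is $\dim V'[\beta]$, where $V'\subset V(\kappa)\otimes V(\la)$ is generated from the singular vectors by $f_i$. Taking the coefficient of $v_\kappa$ gives a map $V'\to V(\la)$. It commutes with $e_i$ and $f_i$, because $\kappa\in\Lambda^i$. It is injective on singular vectors, hence on $V'$. So the number is at most $\dim V(\la)[\beta]$, which is the number of elements $(b_\kappa,b)$.
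\end{proof}

Call a subset $C\subset\CE_\chi(N)$ an \emph{$i$-string} if, for some $\kappa\in\Lambda^i$, the set $\{b_\kappa\}\times C$ is the top string of a component of $\CE_\chi(\kappa)\times\CE_\chi(N)$.

For $\kappa'\in\Lambda^i$, the weight spaces of depth $k\al_i$ in $V(\kappa')\otimes V(\nu)$ have dimension at most one. So both $\{b_{\kappa'}\}\times T(\nu)$ and $T(\nu)\times\{b_{\kappa'}\}$ are the top strings of the Cartan components. By associativity, if $\kappa$ works for $C$, then so does $\kappa+\kappa'$. Hence two $i$-strings are equal or disjoint.

Every element lies in an $i$-string, by Lemma \ref{le:top}. Indeed, the depths occurring in the top string through $(b_\kappa,b)$ lie in a finite set independent of $\kappa$. The values of $\langle\wt,\al_i^\vee\rangle$ on an $i$-string are $p,p-2,\dots,-p$ for some $p$. So moving along the strings defines a seminormal crystal structure on $\CE_\chi(N)$, which is natural in $N$.

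\subsection{Tensor products}
\begin{prop}\label{pr:tensor}
The bijection \eqref{eq:phi} is an isomorphism of crystals, where the left side has the tensor product structure.
\end{prop}

\begin{proof}
Let $C_1\subset\CE_\chi(\la)$ and $C_2\subset\CE_\chi(\mu)$ be $i$-strings, with $|C_1|=p+1$. We must show that the $i$-strings of the right side divide $C_1\times C_2$ according to the tensor product rule.

Choose $\kappa$ such that $\{b_\kappa\}\times C_1$ is a top string $T(\nu)$. Then $\nu=p\omega_i+\kappa'$ with $\kappa'\in\Lambda^i$. After increasing $\kappa$, the set $\{b_{\kappa'}\}\times C_2$ is a top string $T(\nu')$. We obtain identifications
$$\{b_\kappa\}\times C_1\times C_2=T(\nu)\times C_2=T(p\omega_i)\times\{b_{\kappa'}\}\times C_2=T(p\omega_i)\times T(\nu').$$
By associativity, they respect top strings of components. The last set consists of all elements of $\CE_\chi(p\omega_i)\times\CE_\chi(\nu')$ whose depth is a multiple of $\al_i$. So we are reduced to a computation for $\mathfrak{sl}_2$, as in \cite{HKRW}.

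In depth $d\al_i$, use the basis $f_i^kv_{p\omega_i}\otimes f_i^{d-k}v_{\nu'}$. The matrix of $H(r)$ is tridiagonal with nonzero off-diagonal entries, so its eigenvalues are distinct for all $r\geq0$. Transport therefore preserves their order. At $r=\infty$ they are ordered by $k$. At $r=0$ they are the eigenvalues of $f_ie_i$, and are ordered by the distance from the top of the string.

On the other hand, \eqref{eq:eps} gives $\eps_i=k+\max(0,d-p)$, which also increases with $k$. The same set of distances occurs in both decompositions, so the two distances agree. An $i$-string in $C_1\times C_2$ is determined by the weight of its top element. Hence the two decompositions coincide.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{th:main}(2) and (3)]
By Proposition \ref{pr:tensor}, the crystals $\CE_\chi(\la)$ satisfy the hypotheses of Theorem \ref{th:recognize}. So $\CE_\chi(\la)\cong B(\la)$, and $N\mapsto\CE_\chi(N)$ is a monoidal equivalence $\cC(\CE)\to\gcrys$. Its composition with the forgetful functor is the monoidal functor to sets constructed above.

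This equivalence carries the commutor of $\cC(\CE)$ to a coboundary structure on $\gcrys$. By Theorem \ref{th:unique}, that structure is the Kamnitzer--Tingley commutor.
\end{proof}

\end{document}
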